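# Hardt's soap film on the tetrahedron, and a Bernstein theorem for stable soap films

Claude

*Autonomous unpublished manuscript*

**Abstract.** Around 1988 R. Hardt drew a possible soap film on the edges of a tetrahedron, with two tunnels in place of the usual tetrahedral point. We prove that on the regular tetrahedron no film of this kind has the two mirror symmetries of his picture, whatever its genus. On all sufficiently elongated tetrahedra we construct Hardt's film and show that it has less area than every conelike film. It is, however, unstable. Finally, with no assumption of symmetry, orientability or topology, we prove that a stable film close to the tetrahedral cone contains a tetrahedral point, and that an entire stable film of density less than 2 is one of Plateau's three cones.

## 1. Introduction

Let **Y** be the union of three half-planes meeting at 120°. Let **T** be the infinite cone over the edges of a regular tetrahedron. Their densities are 3/2 and $\Theta_T=\frac3\pi\arccos(-\frac13)\approx1.82$.

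As in [BM], a *Plateau surface* is a relatively closed set that obeys Plateau's laws. Near each point it is the image of a plane, **Y** or **T** under a $C^{1,\alpha}$ diffeomorphism whose differential at that point is an isometry. Its *faces*, the components of its regular part, are minimal surfaces.

For $h>0$ let $W_h$ be the solid tetrahedron with vertices
$$A=(-h,0,1),\quad B=(-h,0,-1),\quad C=(h,1,0),\quad D=(h,-1,0),$$
and let $\Gamma_h$ be the union of its edges. It is regular when $h=1/\sqrt2$. We call its four open triangles *facets*, and we call $AC,CB,BD,DA$ the *lateral edges*.

A *film* on $\Gamma_h$ is a compact set $\Sigma\subset W_h$ with $\Sigma\cap\partial W_h=\Gamma_h$ that is a Plateau surface in the interior. Along each edge it must be a single sheet, $C^1$ up to the edge. Near each vertex it must consist of three $C^1$ sectors with a common triple curve. It is *symmetric* if it is invariant under $y\mapsto-y$ and under $z\mapsto-z$.

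A *Hardt film* is a film $M\cup L_1\cup L_2$ of the following form.

- $M$ is a compact connected surface bounded by the lateral edges.
- The singular set consists of two disjoint arcs of $M$: $\gamma_1$ from $A$ to $B$, and $\gamma_2$ from $C$ to $D$.
- $L_1$ and $L_2$ are discs bounded by $AB\cup\gamma_1$ and $CD\cup\gamma_2$.

Hardt's picture [LM, Fig. 1.1.1] is symmetric, and its $M$ has genus one.

### Previous results

On the regular frame, the cone has least area among sets separating the four facets [Ta, LM]. Morgan conjectured that Hardt's film also exists on this frame (see [Hu1]). Huff [Hu2] constructed such a film on a frame modified by zigzags.

Bellettini, Paolini and Pasquarelli [BPP] built, for large $h$, a non-minimal surface with Hardt's topology and less area than any set separating the four facets. They left open the existence of an actual film. They conjectured that it arises as a minimizer in a covering space.

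The corresponding local question is whether tunnels can replace a tetrahedral point [Da, Li, CES]. Caselli and Lihn [CL] recently showed that they cannot, for sets that minimize area among all Lipschitz deformations. They deduced that entire minimizers are cones, and that the cone is the only minimizing film on the regular frame. Their proof uses a large deformation, so it does not apply to films that are only stationary or stable.

For stable films, Wang [Wa] proved a Bernstein theorem under an orientability hypothesis. That hypothesis forbids a face from having the same region on both sides, and so it excludes Hardt's tunnels from the outset.

### New results

**Theorem 1.** *Let $\Sigma$ be a symmetric film on the regular frame that separates some two facets from each other in $W_h$. Then $\Sigma$ is the cone. In particular, the regular frame bounds no symmetric Hardt film of any genus, stable or not.*

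**Theorem 2.** *For all sufficiently large $h$, the frame $\Gamma_h$ bounds a symmetric Hardt film of genus one with area at most $(3+\sqrt3-\frac1{30})h$.*

A compact rectifiable set separating the four facets has area at least $(3+\sqrt3)h$. Indeed, its section at $x=ht$ has length at least $1+\sqrt3-(\sqrt3-1)|t|$ [BPP, §6]. So the film of Theorem 2 beats every conelike film.

**Theorem 3.** *For every $h$, every symmetric Hardt film on $\Gamma_h$ is unstable.*

We also disprove the covering space conjecture of [BPP] (Proposition 5.1).

The last theorem assumes no symmetry. *Stable* means that the second variation is nonnegative for all smooth compactly supported ambient vector fields.

**Theorem 4.**

(a) *A nonzero stable stationary integral 2-varifold in $\mathbb R^3$ with density at infinity less than 2 is a plane, a **Y** or a **T**, with multiplicity one.*

(b) *Suppose stable stationary integral 2-varifolds $\Sigma_j$ in the unit ball converge to **T** with multiplicity one. Then $\Sigma_j$ contains a tetrahedral point for all large $j$.*

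By [CES, Theorem 1.2], the $\Sigma_j$ in (b) are then $C^{1,\alpha}$ perturbations of **T** in a fixed smaller ball. Thus the classification and regularity theorems of [CL] extend from minimizers to stable films. Two parallel planes show that the constant 2 is sharp.

We do not settle whether the regular frame bounds an asymmetric non-minimizing film.

## 2. Preliminaries

We write $|\cdot|$ for length or area, $\nu$ for the outer conormal, $N$ for a local unit normal and $II$ for the second fundamental form. The letter $K$ denotes constants that may change from line to line.

Conormals cancel along triple curves, so a film satisfies
$$\int_\Sigma\operatorname{div}_\Sigma V=\int_{\Gamma_h}V\cdot\nu.\tag{2.1}$$
Similarly, a compact piece $S$ of minimal surface satisfies the *flux balance* $\int_{\partial S}\nu=0$.

We use three known facts.

**(R1)** A stationary integral 2-varifold in an open subset of $\mathbb R^3$ with all densities less than 2 is a multiplicity one Plateau surface. Indeed, its tangent cones are cones over multiplicity one geodesic nets with only triple junctions [AA]. Of the ten such nets [Ta], only those of the plane, **Y** and **T** have length less than $4\pi$. The regularity theorems for these three cones are in [Al], [Si] and [CES, Theorem 1.2].

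**(R2)** If stationary integral varifolds converge to a multiplicity one plane or **Y**, then locally they are eventually diffeomorphic to it, and the sheets converge in $C^1$ [Al, Si].

**(R3)** Triple curves are analytic, and the three sheets are analytic up to them [KNS].

Let $e_1,e_2$ be an orthonormal tangent frame, $N=e_1\times e_2$ and $D_i=D_{e_i}$. The usual second variation formula can be written
$$Q(V)=\int\sum_{i}(N\cdot D_iV)^2+2N\cdot(D_1V\times D_2V).\tag{2.2}$$
Stability means $Q(V)\ge0$ for smooth $V$ with compact support, disjoint from the frame if there is one. It is preserved under varifold convergence.

Call a vector field on $\Sigma$ *admissible* if it is continuous, smooth on each sheet up to the triple curves, and compactly supported away from the frame and the tetrahedral points. Such a field is a $W^{1,2}(\Sigma)$ limit of smooth ambient fields: make it constant on the normal discs of a thin tube around the triple curves, and interpolate. So on a stable surface $Q\ge0$ for all admissible fields.

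**Lemma 2.1.** *Let $\Sigma$ be stable, and let $V_j$ be admissible with $Q(V_j)\to0$. If $V_j\cdot N\to u$ in $L^1$ on a disc contained in a face, then $\Delta u+|II|^2u=0$ on that disc.*

*Proof.* For $\phi$ smooth and supported in the disc, the polarized form is
$$Q(V_j,\phi N)=-\int(V_j\cdot N)(\Delta\phi+|II|^2\phi).$$
It tends to zero by the Cauchy–Schwarz inequality for $Q$. ∎

## 3. The regular tetrahedron

In this section $h=1/\sqrt2$, and **T** is the cone over $\Gamma_h$ from the origin.

**Lemma 3.1.** *A film whose conormal agrees with that of the cone on every edge is the cone.*

*Proof.* Fix an edge, and take a linear function vanishing on the corresponding sector of **T**. On the adjacent face of $\Sigma$ it is harmonic with zero Cauchy data, so that face is planar. Hence the triple curve leaving each vertex starts as a straight segment aimed at the origin.

If $\Sigma$ had no tetrahedral point, these four curves would stay straight by (R3) and would meet at the origin, which is impossible. So $\Sigma$ has a tetrahedral point $P$.

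By (2.1), $\Sigma\cup(\mathbf T\setminus W_h)$ is stationary in $\mathbb R^3$. Its densities at $P$ and at infinity both equal $\Theta_T$. By monotonicity it is a cone with vertex $P$, so it is **T**. ∎

**Proof of Theorem 1.** We bound the flux
$$\Phi=\int_{\Gamma_h}\big(\operatorname{sgn}(y)\,\nu_y+\operatorname{sgn}(z)\,\nu_z\big)$$
from above and below.

*The film on the mirrors.* At an interior point of $\Sigma\cap\{z=0\}$ the tangent cone is invariant under the reflection. An invariant sheet tangent to the mirror is the graph of a function with $u=-u$, so it lies in the mirror.

Discard the discrete set of tetrahedral points and of points where a triple curve crosses the mirror orthogonally. The remaining interior points of $\Sigma\cap\{z=0\}$ form three sets:

- $F_z$, the union of the faces contained in the mirror;
- $Y_z$, the triple curves bounding $F_z$, along which the other two sheets leave the mirror at 60°;
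- $R_z$, the curves along which a face crosses the mirror orthogonally.

Define $F_y,Y_y,R_y$ in the same way. The single sheet along $CD$ is invariant, so it lies in $F_z$. Likewise the sheet along $AB$ lies in $F_y$.

*Upper bound.* On $AB$ and $CD$ we have $\nu=\mp e_x$, so these edges do not contribute to $\Phi$. Each lateral edge has length 2, and the integrand is at most $\sqrt2$. Thus
$$\Phi\le8\sqrt2.\tag{3.1}$$
Equality forces $\nu=(0,\operatorname{sgn}y,\operatorname{sgn}z)/\sqrt2$ on the lateral edges, which is the conormal of the cone.

*Lower bound.* Let $\eta_\delta(z)=\max(-1,\min(1,z/\delta))$. Apply (2.1) to $\eta_\delta(z)e_z$ and use the coarea formula:
$$\int_{\Gamma_h}\eta_\delta(z)\nu_z=\frac1\delta\int_{-\delta}^{\delta}\int_{\Sigma\cap\{z=s\}}|\nabla z|\;ds.$$
The crossing sheets have $|\nabla z|=1$ along $R_z$ and $|\nabla z|=\sqrt3/2$ along $Y_z$. Let $\delta\to0$, and do the same for $y$. This gives
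$$\Phi\ge2|R_y|+2|R_z|+\sqrt3\,|Y_y|+\sqrt3\,|Y_z|.$$

On $Y_z$, the Cauchy–Schwarz inequality gives $\sqrt3\,ds\ge|dx|+\sqrt2\,|dy|$. For almost every $y\in(-1,1)$, the ray from $(h,y,0)$ in the direction $-e_x$ starts in $F_z$ and meets $Y_z$ before it reaches a facet. Hence $\int_{Y_z}|dy|\ge2$. The same argument applies to $Y_y$. Therefore
$$\Phi\ge4\sqrt2+\int_{-h}^hn(t)\,dt,\tag{3.2}$$
where $n(t)$ counts the points of $R_y,R_z,Y_y,Y_z$ in the plane $\{x=t\}$ with weights $2,2,1,1$.

We claim that $n(t)\ge4$ for almost every $t$. We may assume that the plane $\{x=t\}$ avoids the discarded points and is transverse to all faces and triple curves.

The cross $W_h\cap\{x=t,\ yz=0\}$ joins all four facets, so it meets $\Sigma$. Its centre is not a triple point, since no **Y** with spine parallel to $e_x$ has both symmetries. There are three cases.

1. The centre lies in $\Sigma$. By symmetry and transversality it lies in $F_z\cap R_y$ or in $F_y\cap R_z$. It contributes 2, and the endpoints of the flat interval through it contribute 2 more.
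2. The centre is not in $\Sigma$, and the cross meets $F_y\cup Y_y$ or $F_z\cup Y_z$. Then it contains a flat interval and its mirror image, which have four endpoints.
3. The cross meets $R_y$ or $R_z$ away from the centre. That point and its mirror image contribute 4.

This proves the claim. By (3.2), $\Phi\ge4\sqrt2+8h=8\sqrt2$. So equality holds in (3.1), and Lemma 3.1 shows that $\Sigma$ is the cone.

In a Hardt film, $M$ separates the facet $ABC$ from the facet $ACD$. This gives the last assertion. ∎

## 4. Construction of Hardt's film

We build one eighth of the film from its Gauss image and its Hopf differential. This method goes back to Schwarz, and Huff applied it to soap films [Hu1, Hu2]. It leaves one period problem, which we solve by flux and energy estimates.

We work on the dilated frame $2\Gamma_h$. The edge from $2A$ to $2C$ has midpoint $m=(0,1,1)$ and direction $d=(2h,1,-1)$. Assume $h\ge10$ and $0<\varepsilon\le\frac14$. Constants $K$ do not depend on $h$ or $\varepsilon$.

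### Step 1. Weierstrass data

In the unit sphere let
$$G_1=\{N_z<0,\ N\cdot m>0,\ N\cdot d>0\},\qquad G_2=\{N_z<0,\ N_y>\tfrac12,\ N\cdot d<0\}.$$
These are circular triangles on opposite sides of the great circle $N\cdot d=0$. They share the vertex $n_0=(-1,2h,0)/\sqrt{4h^2+1}$. Let $\sigma$ be the open arc of length $\varepsilon$ that starts at $n_0$ and runs along their common boundary.

The domain $G=G_1\cup\sigma\cup G_2$ is a simply connected circular polygon with a slit. Its five vertices, in cyclic order, are listed below. Each is named after the point of the surface that it will produce.

| Name | Position on the sphere | Angle of $G$ | $k_j$ |
|---|---|---|---|
| $O$ | $(1,0,0)$ | $\pi/4$ | $-3/2$ |
| $m$ | $(-1,h,-h)/\sqrt{2h^2+1}$ | $\pi/2$ | $-1$ |
| $q$ | the endpoint of $\sigma$ other than $n_0$ | $2\pi$ | $1$ |
| $a$ | $N\cdot d=0,\ N_y=\frac12,\ N_z<0$ | $\beta$ | $-3/2$ |
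| $p$ | $(-\frac{\sqrt3}2,\frac12,0)$ | $\pi/2$ | $-1$ |

Here $\cos\beta=2/(\sqrt3|d|)$, so $\beta<\pi/2$. The side $Om$ lies on $N\cdot m=0$. The sides $mq$ and $qa$ lie on $N\cdot d=0$. The side $ap$ lies on $N_y=\frac12$, and $pO$ lies on $N_z=0$.

Let $g$ be a Riemann map from the upper half-plane onto the stereographic image of $G$, with finite prevertices $\zeta_j$. Put
$$\varphi=c\prod_j(\zeta-\zeta_j)^{k_j}\,d\zeta^2.$$
Since $\sum k_j=-4$, this differential is regular and nonzero at infinity. Choose $c\neq0$ so that $\varphi$ is real along $pO$. It is then real with the opposite sign along $ap$, and imaginary along the other three sides. Define
$$X=\operatorname{Re}\int\Big(\frac{1-g^2}2,\ \frac{i(1+g^2)}2,\ g\Big)\frac{\varphi}{dg}.$$
This is a minimal immersion with Gauss map $g$ and $II=-\operatorname{Re}\varphi$.

Near $\zeta_j$, the form $\varphi/dg$ behaves like $(\zeta-\zeta_j)^{\theta_j/\pi-1}d\zeta$, where
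$$\theta_O=\frac\pi4,\quad\theta_m=\frac\pi2,\quad\theta_q=\pi,\quad\theta_a=\frac\pi2-\beta,\quad\theta_p=\frac\pi2.$$
So $X$ parametrizes a compact disc $S$ with these boundary angles. In particular, $q$ is a regular boundary point.

### Step 2. The boundary

Where $\varphi$ is imaginary, the boundary tangent $dX$ is orthogonal to both $N$ and $dN$. Hence $\ell=Om$ is a segment parallel to $(0,1,1)$, and $e=mqa$ is a segment parallel to $d$.

Where $\varphi$ is real, $dX=\rho\,dN$ along the boundary, with $\rho\ne0$. Choose the sign of $c$ so that $\rho>0$ on $\tau=pO$. Then $\rho<0$ on $\gamma=ap$. It follows that:

- Along $\tau$, from $p$ to $O$, the coordinate $z$ is constant, $x$ increases, and $y$ first increases and then decreases.
- Along $\gamma$, from $a$ to $p$, the coordinate $y$ is constant, $x$ increases, and $z$ decreases.

The arc $\tau$ leaves $O$ in the direction $e_y$, and $\theta_O$ is acute. So $\ell$ leaves $O$ in the direction $+(0,1,1)$. Similarly $\theta_a$ is acute, so $e$ leaves $a$ in the direction $+d$. After a translation and a dilation,
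$$O=0,\quad m=(0,1,1),\quad a=m-bd=(-2hb,\,1-b,\,1+b),\quad p=(-\xi,\,1-b,\,0),$$
with $b>0$ and $0<\xi<2hb$. **The period problem is $b=1$.**

For fixed $h$, the number $b$ depends continuously on $\varepsilon$. To see this, fix the prevertices of $O,a,p$. The boundaries of the domains are uniformly locally connected, so $g$ varies continuously in the uniform norm [Po, §2.2], and the other two prevertices vary continuously. Near each prevertex, Schwarz reflection writes a Möbius transform of $g$ as a fixed power of $\zeta-\zeta_j$ times a nonvanishing holomorphic function. That function also varies continuously. Hence so does the ratio $|e|/|\ell|$, which determines $b$.

### Step 3. The disc is a graph

Project $\partial S$ to the $xz$-plane. Along $\gamma$ the slope $-dz/dx=N_x/N_z$ increases. At $a$ it equals $(N_y+|N_z|)/(2h|N_z|)$, which exceeds the corresponding slope $1/(2h)$ of $e$. So $\gamma$ projects below $e$, and $\partial S$ projects homeomorphically onto a Jordan curve.

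Since $N_y>0$ in $G$, the projection is a local diffeomorphism in the interior. By degree theory, $S$ is a graph over the domain bounded by that curve.

This determines the conormals:
$$\nu=-e_z\ \text{ on }\tau,\qquad\nu=-\tfrac12\mu-\tfrac{\sqrt3}2e_y\ \text{ on }\gamma.\tag{4.1}$$
Here $\mu$ is the unit normal of $\gamma$ in its plane, with $\mu\,ds=(|dz|,0,|dx|)$.

Put $\Lambda=1+b$. The maximum principle, applied after reflecting $S$ across the plane of $\tau$ in the case of $y$, gives
$$-2hb\le x\le0,\qquad|y|\le\Lambda,\qquad0\le z\le\Lambda\quad\text{on }S.\tag{4.2}$$
By Step 2,
$$\int_\gamma\mu=(\Lambda,\,0,\,2hb-\xi),\qquad0\le|\gamma|-(2hb-\xi)\le\Lambda,\qquad|\tau|\le\xi+4\Lambda.\tag{4.3}$$

### Step 4. The period problem

**Claim 1.** *There is an absolute constant $\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$ and $h$ larger than an absolute constant, $b\ge1$ implies $\xi\ge h\Lambda/20$.*

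Use flux balance in the direction $d$ on the part of $S$ with Gauss image $G_2$. Its boundary consists of $\gamma$, part of $\tau$, the curve with Gauss image $\sigma$, and part of $e$. We have $\nu\cdot d=0$ on $e$ and $\nu\cdot d=1$ on $\tau$. By (4.1) and (4.3),
$$-\int_\gamma\nu\cdot d=h+\frac\xi2+\frac{\sqrt3}2|\gamma|\ge h(1+\sqrt3\,b)-\xi.$$

Along $\sigma$ we have $\nu\cdot d\;ds=\pm(d\times N)\cdot dX^\perp$, where $X^\perp$ is the component of $X-m$ orthogonal to $d$. By (4.2),
$$|X^\perp|\le\Big|X-m-\frac x{2h}d\Big|\le K\Lambda.$$
Integrate by parts along $\sigma$. The endpoint $q$ contributes nothing, because $X^\perp=0$ there. The other endpoint $r$ lies on $\tau$, and $d\times n_0=(2h,1,4h^2+1)/\sqrt{4h^2+1}$. Hence
$$\Big|\int_\sigma\nu\cdot d\Big|\le|(d\times n_0)\cdot(r-m)|+K\varepsilon h\Lambda\le2h+\xi+K\Lambda+K\varepsilon h\Lambda.$$

Flux balance now gives
$$h(\sqrt3\,b-1)\le3\xi+K\Lambda+K\varepsilon h\Lambda.$$
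If $b\ge1$, the left side is at least $0.36\,h\Lambda$. The claim follows when $K\varepsilon_0\le0.1$ and $K\le0.1h$.

**Claim 2.** $\xi\le K\Lambda/\varepsilon$.

The function $v=\min(-x,\xi)$ equals $0$ on $\ell$ and $\xi$ on $\gamma$. We have $\nu_x=0$ on $\tau$ and $\int_\gamma|\nu_x|=\Lambda/2$. On $e$, which has length $b|d|$, we have $|\nu_x|\le\sqrt2/|d|$. Since $x$ is harmonic,
$$\int_S|\nabla v|^2=-\int_{\partial S}v\,\nu_x\le2\Lambda\xi.$$

By conformal invariance this energy can be computed on $G$. For $0<s<\varepsilon/2$, an arc of the circle $N_z=-s$ runs inside $G$ from the side $Om$, through $\sigma$, to the side $ap$. The Cauchy–Schwarz inequality on these arcs shows that the energy is at least $\varepsilon\xi^2/(2\pi)$. This proves the claim.

**Claim 3.** *For fixed $h$, we have $b>1$ when $\varepsilon$ is small enough.*

If $b\le1$, then $\int_S|\nabla z|^2=\int_{\partial S}z\,\nu_z\le Kh$. On the other hand, each circle about $n_0$ with radius between $\varepsilon$ and $\frac12$ contains an arc in $G_1$ from the side $pO$, where $z=0$, to the side $mq$, where $z\ge1$. So the energy is at least $K^{-1}\log(1/(2\varepsilon))$. These bounds are incompatible for small $\varepsilon$.

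For large $h$, Claims 1 and 2 give $b<1$ at $\varepsilon=\varepsilon_0$. By Claim 3 and continuity, some $\varepsilon<\varepsilon_0$ gives $b=1$. Fix this $\varepsilon$. By Claim 1,
$$\xi\ge h/10.\tag{4.4}$$

### Step 5. Assembly

Now $a=2A$. The arcs $\ell,\gamma,\tau$ lie in the planes $x=0$, $y=0$, $z=0$ respectively. By the strong maximum principle, the interior of $S$ lies in the open octant $\{x<0,\ y>0,\ z>0\}$.

The two reflections and the half-turn $(x,y,z)\mapsto(-x,z,y)$ about $\ell$ generate a group of order 8 that permutes the octants simply transitively. Let $M$ be the union of the eight images of $S$. Let $L_1$ be the region of the plane $y=0$ bounded by the edge $[2A,2B]$, the arc $\gamma$ and its mirror image. Let $L_2$ be the image of $L_1$ under the half-turn.

Different copies of $S$ can meet only in the coordinate planes. In the plane $y=0$, the disc $L_1$ lies in $x\le-\xi$, while the copies of $\tau$ lie in $x\ge0$. The plane $z=0$ is similar. So the pieces meet only along their intended common boundaries.

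By Schwarz reflection, $M$ is smooth across the copies of $\ell$ and $\tau$. At $O$ the Weierstrass data are regular in the coordinate $(\zeta-\zeta_O)^{1/4}$, so the eight sectors form a smooth disc. At $p$, two sectors likewise form a smooth half-disc. By (4.1), $L_1$ meets the two adjacent sheets at 120°. The normal of $S$ is continuous up to the vertex $a$.

On $S\setminus e$ we have $z<1-x/(2h)$ by Step 3. We also have $y<1+x/(2h)$, by the maximum principle on $S$ reflected across $z=0$. So $\Sigma=M\cup L_1\cup L_2$ meets the boundary of the tetrahedron only in the frame. It is therefore a symmetric Hardt film on $2\Gamma_h$.

The eight quadrilaterals have 20 edges and 11 vertices in all, so $\chi(M)=-1$. The surface $M$ has one boundary curve, and it is orientable because it is properly embedded in a ball. Its genus is one.

### Step 6. Area

Apply (2.1) to the position field. Each of the two non-lateral edges contributes $8h$, so
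$$2|\Sigma|=16h+8\int_em\cdot\nu.$$
Since $m\cdot\nu=0$ on $\ell$, flux balance on $S$ together with (4.1) and (4.3) gives
$$\int_em\cdot\nu=|\tau|+\frac{\sqrt3}2|\gamma|+\frac{2h-\xi}2\le(1+\sqrt3)h-\frac{\sqrt3-1}2\,\xi+K.$$
Rescale by $\frac12$. By (4.4), the resulting film on $\Gamma_h$ has area at most
$$\Big(3+\sqrt3-\frac{\sqrt3-1}{20}\Big)h+K.$$
Since $(\sqrt3-1)/20>1/30$, Theorem 2 follows. ∎

## 5. Instability

**Proof of Theorem 3.** As in Section 3, symmetry forces $L_1\subset\{y=0\}$ and $L_2\subset\{z=0\}$.

Let $N$ be the normal of $M$ pointing to the side that contains the facets $ABC$ and $ABD$. Put $J=N\cdot e_x$. This function is even under both reflections, so it is continuous across $\gamma_1$ and $\gamma_2$.

Along $AC$ the sheet lies between two facets, so $N$ is a nonnegative combination of $(-1,2h,0)$ and $(-1,0,-2h)$. Hence $J<0$ near the closed lateral edges. Every face of $M$ is adjacent to a lateral edge, since it either contains one in its boundary or runs along one side of some $\gamma_i$ up to a vertex. So $J$ takes negative values on every face of $M$.

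We claim that $J>0$ somewhere. Otherwise a generic line parallel to the $x$-axis would cross $M$ always in the same sense, and hence at most once. But $\gamma_1$ and $\gamma_2$ meet the $x$-axis at two distinct points. By symmetry they meet it orthogonally, with the flat sheet along the axis. Near each of these points $M$ is therefore a Lipschitz graph over a neighbourhood of the origin in the $yz$-plane. So lines near the axis cross $M$ at least twice, which proves the claim.

Let $\eta$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\psi_\delta=\eta(J/\delta)$ on $M$, and extend it over $L_1$ and $L_2$ so that $\psi_\delta e_x$ is admissible. On $L_1$ and $L_2$ we have $N\cdot e_x=0$. So (2.2) gives
$$Q(\psi_\delta e_x)=\int_MJ^2|\nabla\psi_\delta|^2\le K\int_{\{0<J<\delta\}}|\nabla J|^2\longrightarrow0.$$
If the film were stable, Lemma 2.1 would make $\max(J,0)$ a solution of the Jacobi equation, and hence analytic, on each face. This is impossible on a face where $J$ takes both signs. ∎

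In [BPP] the film is sought as the projected jump set of a minimizing BV function on a triple cover. The cover is branched along $\Gamma_h$ and along two auxiliary "invisible wires" $\{x=-sh,\ y=0\}$ and $\{x=sh,\ z=0\}$. The conjecture in [BPP, §7] states that minimizers avoid these wires when $s=(2-\sqrt3)/100$ and $h>16$.

**Proposition 5.1.** *Fix $0<s<2-\sqrt3$. For all large $h$, the closure of every minimizer meets an invisible wire.*

*Proof.* By [BPP, §5.1], almost every section $x=ht$ of a competitor has length at least
$$\lambda(t)=\begin{cases}2-2|t|,&|t|<s,\\ \min\{2+2|t|,\ 1+\sqrt3-(\sqrt3-1)|t|\},&s<|t|<1.\end{cases}$$
These lengths are attained. For $|t|>s$, use the two long sides of the rectangular section or its Steiner tree, as in the competitor of [BPP, §6]. For $|t|<s$, both pairs of opposite sides are admissible, since both occur in that competitor and the cover is a product over this slab. Use the shorter pair there.

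Each of the five transitions costs at most the area of one cross-section. So a minimizer $E$ satisfies $|E|\le h\int\lambda+K$. By the coarea formula, the images under $t=x/h$ of the two measures $h^{-1}dA$ and $h^{-1}|\nabla x|^2dA$ on $E$ both converge to $\lambda\,dt$ as $h\to\infty$.

Suppose that minimizers avoid the wires along a sequence $h\to\infty$. They are then stationary under flows preserving $\Gamma_h$, and they lie in $W_h$ by the maximum principle. For $\eta\in C_c^\infty(0,\frac12)$, the field
$$V=\eta(x/h)\Big(1,\ \frac y{h+x},\ \frac{-z}{h-x}\Big)$$
is tangent to the frame. On $E$,
$$\operatorname{div}_EV=h^{-1}\eta'\,|\nabla x|^2+O(h^{-1}|\eta|+h^{-2}|\eta'|).$$
Integrating and passing to the limit gives $|\int\eta'\lambda|\le K\int|\eta|$ for every such $\eta$. So $\lambda$ is Lipschitz on $(0,\frac12)$. But it jumps at $s$, a contradiction. ∎

## 6. Stable films cannot avoid the tetrahedral point

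Ros [Ro] used harmonic one-forms to destabilize smooth one-sided minimal surfaces. The following pointwise version of his identity needs no orientation and produces no terms on the triple curves.

**Lemma 6.1.** *Let $U$ be an admissible field with tangential part $U^\top$. Then*
$$\sum_{e\in\{e_x,e_y,e_z\}}Q(e\times U)=\int(\operatorname{div}U^\top)^2+(\operatorname{curl}U^\top)^2.$$

*Proof.* Put $u_{ij}=e_j\cdot D_iU$ for $i,j\in\{1,2\}$. Summing the first term of (2.2) over $e$ gives $\sum_i|D_iU\times N|^2=\sum u_{ij}^2$. Since $(e\times v)\times(e\times w)=(e\cdot(v\times w))\,e$, summing the second term gives $2\det(u_{ij})$. The total is
$$(u_{11}+u_{22})^2+(u_{12}-u_{21})^2.$$
The normal part of $U$ adds to $(u_{ij})$ a multiple of $II$. This is symmetric and trace free, so it does not affect the total. ∎

**Proof of Theorem 4(a).** By monotonicity and (R1), the varifold is a Plateau surface $\Sigma$, and its tangent cones at infinity are planes, **Y**'s or **T**'s. If some point has density equal to the density at infinity, then $\Sigma$ is a cone by monotonicity. By (R2), this settles the first two cases.

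It remains to rule out the case in which the density at infinity is $\Theta_T$ and there is no tetrahedral point.

*Step 1. The end.* By (R2), for all large $r$ the rescaled surface $\Sigma/r$ is $C^1$-close to a rotation of **T** in the annulus $\{\frac14<|X|<4\}$. So outside a ball $B_{r_0}$, the surface consists of six *wings* joined along four triple rays. It meets each large sphere in a tetrahedral graph. Its dyadic annuli are, after rescaling, uniformly bi-Lipschitz to those of **T**.

There is no tetrahedral point, so the four rays are the ends of two complete triple curves. Label the rays $1,2,3,4$ so that one of these curves, $\gamma$, joins $1$ to $2$.

Push $\gamma\cap\overline{B_{r_0}}$ off $\Sigma$ into the sector that starts in the spherical triangle $134$. The resulting arc ends in a triangle with vertex $2$, hence in a different triangle. Close it up outside the ball. The linking number with this loop is represented by a smooth map
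$$\theta:\Sigma\cap\overline{B_{r_0}}\to\mathbb R/\mathbb Z$$
of degree $\pm1$ on the cycle $134$. (This use of a tunnel follows [Da, Li, CL].)

On the boundary graph, $\theta$ is homotopic to a map that is constant at the vertices and winds an integer number of times along each edge. Perform this homotopy in one annulus. Beyond it, let $\theta$ wind the same number of times across each wing. We obtain a closed one-form $\alpha=d\theta$ on $\Sigma$ with
$$|\alpha|\le\frac K{1+|X|},$$
and with nonzero period on the cycle $134$ of every large sphere. In this proof $K$ may depend on $\Sigma$.

*Step 2. A harmonic representative.* Let $\Sigma_k=\Sigma\cap B_{2^kr_0}$. Let $H^1(\Sigma_k)$ consist of the functions that are $H^1$ on each sheet and have matching traces on the triple curves.

For fixed $n$, minimize $\int_{\Sigma_n}|\alpha+df|^2$ over $f\in H^1(\Sigma_n)$. Let $E_k$ be the energy of the minimizer on $\Sigma_k$. Comparison with $f=0$ gives $E_n\le K(n+1)$.

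For $k<n$, replace $f$ on $\Sigma_k$ by its mean over $\Sigma_{k+1}\setminus\Sigma_k$, and interpolate on that annulus. Minimality and the uniform Poincaré inequality on the annuli give
$$E_{k+1}\le K(k+1)+K(E_{k+1}-E_k).$$
Thus $E_k\le(1-K^{-1})E_{k+1}+k+1$. Iterating gives $E_k\le K(k+1)$, with a new constant independent of $n$.

Let $n\to\infty$ along a subsequence. We obtain a weakly harmonic form $\omega=\alpha+df$ on $\Sigma$, with the same periods as $\alpha$, such that
$$\int_{\Sigma\cap B_r}|\omega|^2\le K\log r\quad\text{for large }r.\tag{6.1}$$

This form is smooth up to the triple curves. Indeed, by (R3) the three sheets near a triple point have conformal parametrizations by a half-disc that agree on the diameter. Let $f_1,f_2,f_3$ be a local primitive of $\omega$ in these parametrizations. Their differences have zero Dirichlet data and their sum has zero Neumann data, so all three extend by reflection.

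Identify $\omega$ with a tangent vector field. Along a triple curve with unit tangent $t$, its three values are $a\,t+b_i\nu_i$, with
$$\text{the same }a\text{ on all three sheets},\qquad b_1+b_2+b_3=0.\tag{6.2}$$
These are the tangential projections of the single vector $a\,t+\frac23\sum b_i\nu_i$. So $\omega=U^\top$ for some continuous field $U$ that is smooth on each sheet.

*Step 3. Stability.* Let $\chi_r$ be a cutoff equal to $1$ on $B_r$, supported in $B_{2r}$, with $|\nabla\chi_r|\le2/r$. Since $\omega$ has zero divergence and curl, Lemma 6.1 and (6.1) give
$$\sum_eQ(e\times\chi_rU)=\int|\nabla\chi_r|^2|\omega|^2\le\frac{K\log r}{r^2}\longrightarrow0.$$
Each term on the left is nonnegative. By Lemma 2.1, the tangent field $Z=\omega\times N$ satisfies $\Delta Z+|II|^2Z=0$ componentwise on every face.

We now show, as in [Ro], that *on a nonplanar face, $\omega=w^\top$ for a constant vector $w$.*

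The normal component of the equation for $Z$ is $\langle II,\nabla Z\rangle=0$. Both $II$ and $\nabla\omega$ lie in the two-dimensional space of symmetric trace free tensors, and $\nabla Z$ is $\nabla\omega$ rotated by a right angle in that space. So $\nabla\omega=\rho\,II$ for some function $\rho$, wherever $II\ne0$.

It follows that $w=\omega+\rho N$ has purely normal differential, say $dw=\kappa N$ for a one-form $\kappa$. Taking the exterior derivative gives $\kappa\wedge dN=0$. Since $dN$ has rank two, $\kappa=0$. So $\omega=w^\top$ on an open set, with $w$ constant. The field $\omega-w^\top$ is harmonic, so it vanishes on the whole face.

*Step 4. Contradiction.* Follow the three sheets along $\gamma$. They match the wings $\{12,13,14\}$ bijectively with the wings $\{12,23,24\}$. So at least two of these sheets join two different wings.

Let $F$ be the face containing such a sheet. The six sectors of **T** lie in distinct planes. So on every large annulus, the tangent planes of the two wings in $F$ differ by a definite angle. In particular $F$ is nonplanar, and $\omega=w^\top$ on $F$. The same observation gives
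$$\int_{F\cap B_r}|w^\top|^2\ge K^{-1}|w|^2r^2\quad\text{for large }r.$$
By (6.1), $w=0$.

So $\omega$ vanishes on two of the three sheets along $\gamma$. By (6.2), it has zero boundary values on the third sheet, and so it vanishes on that face too. The same argument applies to the other complete triple curve.

Hence $\omega=0$ on all six wings. This contradicts its nonzero period. ∎

**Proof of Theorem 4(b).** Let $\Theta_j(X,r)$ denote the density ratio of $\Sigma_j$ in $B_r(X)$. By monotonicity and (R1), $\Sigma_j$ is a Plateau surface in $B_{1/2}$ for large $j$. Suppose that, along a subsequence, it has no tetrahedral point there. Put
$$r_j=\inf\{r:\ \Theta_j(X,r)\ge1.7\ \text{ for some }X\in\overline{B_{1/4}}\}.$$

All densities in $B_{1/2}$ are at most $3/2$, so monotonicity and compactness give $r_j>0$. Since $\Theta_T>1.7$, we have $r_j\to0$. Choose $X_j\in\overline{B_{1/4}}$ with $\Theta_j(X_j,2r_j)\ge1.7$. Upper semicontinuity of density gives $X_j\to0$.

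A subsequence of $(\Sigma_j-X_j)/r_j$ converges to a stable stationary integral varifold in $\mathbb R^3$ with density at infinity at most $\Theta_T$. By the choice of $r_j$, all its densities are at most $1.7$, so it is not a **T**. Its density ratio on $\overline{B_2}$ is at least $1.7$, so it is neither a plane nor a **Y**. This contradicts (a). ∎
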